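# Hydrodynamics and large deviations of the Landau–Lifshitz–Navier–Stokes equations at the critical scaling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the fluctuating Navier–Stokes equations in dimensions two and three, with noise intensity $\varepsilon$ and Galerkin cutoff $N$. Large deviation bounds were known in $d=3$ when $\varepsilon N^5\to0$. We prove them up to and including the critical scaling, which is $\varepsilon\log N\to\lambda^2$ for $d=2$ and $\varepsilon N\to\lambda^2$ for $d=3$. The Landau–Lifshitz action with the bare viscosity is correct exactly when $\lambda=0$. For $\lambda>0$, the hydrodynamic limit and the action both contain a strictly larger viscosity. In $d=2$ we obtain a full large deviation principle, with viscosity $(1+\lambda^2/8\pi)^{1/2}$.

## 1. Introduction

### 1.1 The model

Let $d\in\{2,3\}$. Let $H$ be the space of mean-zero, divergence-free $L^2$ vector fields on $\mathbb T^d=(\mathbb R/\mathbb Z)^d$, with norm $|\cdot|$. Let $A=-\Delta$ and $V=D(A^{1/2})$, with $\|y\|_V=|A^{1/2}y|$.

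Fix an orthonormal basis $(e_j)$ of real plane waves $\sqrt2\,\alpha\cos(2\pi k\cdot x)$ and $\sqrt2\,\alpha\sin(2\pi k\cdot x)$, with $\alpha\perp k$. If $k_j$ is the wave vector of $e_j$, then $Ae_j=a_je_j$ with $a_j=4\pi^2|k_j|^2$. Let $\Pi_K$ be the projection onto $H_K=\operatorname{span}\{e_j:|k_j|_*\le K\}$. Following [KRYZ], $|\cdot|_*$ is the Euclidean norm if $d=2$ and the maximum norm if $d=3$. Put $\mathcal T=\bigcup_KH_K$ and
$$b(u,v,w)=\int(u\cdot\nabla)v\cdot w\,dx,\qquad \langle B(u),\varphi\rangle=-b(u,\varphi,u).$$

The Galerkin Landau–Lifshitz–Navier–Stokes equation is the SDE on $H_N$
$$du=-\big(Au+\Pi_NB(u)\big)\,dt+\sqrt{2\varepsilon}\,A^{1/2}dW,\tag{1.1}$$
where $W$ is a standard Brownian motion in $H_N$. Solutions are global because $\langle B(u),u\rangle=0$. For $\bar u\in H$, let $\mathbf P^{\bar u}$ be the law on $[0,T]$ of the solution with initial law $\mu^{\bar u}_\varepsilon=\mathcal N(\Pi_N\bar u,\varepsilon\Pi_N)$. The law $\mathbf P=\mathbf P^0$ is stationary.

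Set $\ell_N=\log N$ if $d=2$, and $\ell_N=N$ if $d=3$. All limits are taken along a sequence such that
$$N\in\mathbb N+\tfrac12,\qquad N\to\infty,\qquad \varepsilon\ell_N\to\lambda^2\in[0,\infty).\tag{1.2}$$

### 1.2 Previous results

Cerrai and Debussche [CD] proved a large deviation principle in a joint limit of vanishing noise intensity and correlation length. They treated the two-dimensional equation with non-conservative noise, which is subcritical. The thermal noise in (1.1) is one derivative rougher, so (1.1) is critical for $d=2$ and supercritical for $d=3$.

The best large deviation result for (1.1) that I know of is due to Gess, Heydecker and Wu [GHW]. For $d=3$ and $\varepsilon N^5\to0$, they prove the upper bound with viscosity $1$. They prove the lower bound on closures of weak–strong uniqueness classes, including $L^4_{t,x}$. Their scaling condition makes the Itô correction in the energy balance vanish.

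At the critical scaling $\lambda>0$, the known results concern Gaussian fluctuations about equilibrium. Kotitsas, Romito, Yang and Zhu [KRYZ], building on [CGT] and [JP], show that under $\mathbf P$ the field $u/\sqrt\varepsilon$ converges to a *linear* equation with a viscosity $\nu=\nu_d(\lambda)>1$. They find
$$\nu_2(\lambda)=\sqrt{1+\lambda^2/(8\pi)}.$$
Such a renormalisation was predicted in [FNS]. We set $\nu_d(0)=1$.

For lattice gases in $d=3$, the Navier–Stokes limit is due to Esposito, Marra and Yau [EMY]. Quastel and Yau [QY] obtained Leray solutions and large deviations. Their speed is $N$ for lattice spacing $1/N$, so their regime corresponds to $\lambda>0$, far outside the range of [GHW]. In $d=2$ the lattice gas viscosity diverges [LRY]. Enhanced viscosity has also been derived for a different mechanism, advection by an external random field [FGL, DH].

To my knowledge, both the nonlinear hydrodynamic limit and the large deviations of (1.1) at the critical scaling were open.

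### 1.3 Results

Fix $\theta>d/2$ and let $\mathbb X=C([0,T];H^{-\theta})$. For $w\in\mathbb X\cap L^\infty(0,T;H)\cap L^2(0,T;V)$, define the distribution
$$\mathfrak f(w)=\partial_tw+\nu Aw+B(w),\qquad \nu=\nu_d(\lambda).$$
If $\mathfrak f(w)\in L^2(0,T;V')$, set
$$\operatorname{Def}(w)=\sup_{0\le t\le T}\Big\{\tfrac12|w_t|^2-\tfrac12|w_0|^2+\int_0^t\big(\nu\|w\|_V^2-\langle\mathfrak f(w),w\rangle\big)\,dr\Big\}\ge0,$$
$$I_{\bar u}(w)=\tfrac12|w_0-\bar u|^2+\frac1{4\nu}\int_0^T\|\mathfrak f(w)\|_{V'}^2\,dt+\operatorname{Def}(w).$$
For all other $w\in\mathbb X$, set $I_{\bar u}(w)=\infty$.

The term $\operatorname{Def}$ measures the violation of the energy inequality. By the classical energy equality it vanishes on $L^4:=L^4((0,T)\times\mathbb T^d)$. If $d=2$, Ladyzhenskaya's inequality shows that every path of finite rate lies in $L^4$.

**Theorem 1.** *Assume (1.2) and let $\bar u\in H$. Then $I_{\bar u}$ has compact level sets in $\mathbb X$. For closed $C\subset\mathbb X$ and open $O\subset\mathbb X$,*
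$$\limsup\varepsilon\log\mathbf P^{\bar u}(C)\le-\inf_CI_{\bar u},\qquad\liminf\varepsilon\log\mathbf P^{\bar u}(O)\ge-\inf_{O\cap L^4}I_{\bar u}.$$
*In particular, the full large deviation principle holds for $d=2$.*

The set $\mathcal L=\{I_{\bar u}=0\}$ consists of the Leray solutions of
$$\partial_tw+\nu Aw+B(w)=0,\qquad w_0=\bar u,$$
meaning the weak solutions that satisfy the energy inequality from time $0$.

**Corollary 2.** *Assume (1.2). Start (1.1) from any laws whose relative entropy with respect to $\mu_\varepsilon^{\bar u}$ is $o(1/\varepsilon)$. Then $\operatorname{dist}_{\mathbb X}(u,\mathcal L)\to0$ in probability. If $d=2$, $u$ converges to the unique Navier–Stokes solution with viscosity $\sqrt{1+\lambda^2/(8\pi)}$.*

For $d=3$, the case $\lambda=0$ improves the condition $\varepsilon N^5\to0$ to $\varepsilon N\to0$. This is the sharp threshold for the bare action. Indeed, for $\bar u=e_j$ the limit is $e^{-\nu a_jt}e_j$, so the upper bound with viscosity $1$ fails for every $\lambda>0$.

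**Scope.** As in [GHW], the three-dimensional lower bound is restricted to a class of paths with energy equality. We treat only the Galerkin regularisation, while [GHW] also treats mollified noise. Our topology is weaker than theirs, and necessarily so: the mean thermal energy is of order $\varepsilon N^d$, which diverges at the critical scaling. The only non-classical input is Theorem A below, from [KRYZ]. It is used only to identify $\nu$ when $\lambda>0$.

### 1.4 Method

The starting point is the idea of [CD], which builds on [DPD]. One works in a negative Sobolev space and lets the energy diverge, because the divergent part of $u\otimes u$ is a constant matrix that the equation does not see. Here this cancellation reads
$$b(e_j,\,\cdot\,,e_j)=0.\tag{1.3}$$

In [CD] the remaining Wick square is small at each fixed time. That is false for (1.1). However, (1.3) makes the Wick square an exact Gaussian divergence. Its time integrals can then be estimated by the Feynman–Kac method of [KOV], and they are negligible when $\lambda=0$.

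When $\lambda>0$ we use a corrector, as in [LY, CGT]. Correctors are polynomials of high degree, so they have no exponential moments. The main new step is to replace the corrector by a bounded function of the modes above a scale $M$, where $\varepsilon^{-1/2}\ll M\ll N$. Those modes have spectral gap at least $M^2$, which exceeds the large deviation speed. This turns an $L^2$ fluctuation–dissipation relation into a superexponential one.

## 2. Gaussian estimates

### 2.1 The generator

Let $\eta=u/\sqrt\varepsilon$. Let $\mu$ be the standard Gaussian measure on $H_N$, with expectation $E$. Write $D$ for the gradient in $\eta$, and put $\mathcal D=A^{1/2}D$. Its adjoint acts on $H_N$-valued functions by
$$\mathcal D^*G=\langle A^{1/2}G,\eta\rangle-\sum_jD_j\langle A^{1/2}G,e_j\rangle.$$
For scalar $F$ we have $\mathcal D^*(FG)=F\mathcal D^*G-\langle\mathcal DF,G\rangle$.

Put $S=\mathcal D^*\mathcal D$ and $\|F\|_1^2=E|\mathcal DF|^2$. For centred $F$, put $\|F\|_{-1}^2=E[FS^{-1}F]$. Then $\|\mathcal D^*G\|_{-1}^2\le E|G|^2$. For linear maps, $\|\cdot\|$ is the operator norm and $|\cdot|$ is the Hilbert–Schmidt norm. We often use
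$$b(u,v,w)=-b(u,w,v),\qquad|b(u,v,w)|\le\|u\otimes w\|_{L^2}\|v\|_V,\qquad\sum_{|k_j|_*\le K}a_j^{-1}\le C\ell_K\quad(K\ge2).$$

The generator of $\eta$ is
$$L=-S+\mathcal A,\qquad\mathcal AF=\sqrt\varepsilon\,b(\eta,DF,\eta).$$
The Dynkin martingale of $F$ has quadratic variation $2\int|\mathcal DF|^2dt$. Gaussian integration by parts in the last argument of $b$ gives
$$E[F\,\mathcal AG]=\sqrt\varepsilon\,E\,b(\eta,DG,DF).\tag{2.1}$$
Two further terms appear and vanish: $\sum_jb(e_j,DG,e_j)=0$ by (1.3), and $\sum_{i,j}b(\eta,e_i,e_j)D_iD_jG=0$ by antisymmetry.

Thus $\mathcal A$ is antisymmetric and $\mu$ is invariant. Since $\mathcal A$ changes parity and raises the degree by at most one, it maps the $j$-th Wiener chaos into the chaoses $j\pm1$. With $\iota F(\eta)=-F(-\eta)$ we have $L^*=\iota L\iota$. Hence, as also used in [GHW],
$$(-\eta_{t-r})_{0\le r\le t}\ \text{ has the same law as }\ (\eta_r)_{0\le r\le t}\ \text{ under }\mathbf P.\tag{2.2}$$

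The next lemma includes the graded sector condition of [CGT, KRYZ].

**Lemma 3.** *For a polynomial $F$, let $\tau_j(F)=\sum_{i,i'}b(e_i,e_{i'},e_j)D_iD_{i'}F$. Let*
$$m_j(F)=\sum a_iE(D_iD_{i'}F)^2,$$
*where the sum is over pairs $(i,i')$ with $k_j=\pm k_i\pm k_{i'}$. If $\deg F\le n$, then, with $C$ independent of $n$ and $N$,*
$$E\tau_j(F)^2\le Ca_j\ell_Nm_j(F),\qquad\sum_jm_j(F)\le Cn\|F\|_1^2,\qquad\|\mathcal AF\|_{-1}\le C\sqrt n\,\|F\|_1.$$

*Proof.* The coefficient $b(e_i,e_{i'},e_j)=-b(e_i,e_j,e_{i'})$ is bounded by $Ca_j^{1/2}$ and vanishes unless $k_j=\pm k_i\pm k_{i'}$. Any two indices leave boundedly many choices for the third. Cauchy–Schwarz with weights $a_i$ gives the first bound. The second follows from $E|DP|^2\le nEP^2$, valid for $\deg P\le n$.

One more integration by parts in (2.1) gives
$$E[G\,\mathcal AF]=\sqrt\varepsilon\sum_jE\big[\tau_j(F)D_jG-\tau_j(G)D_jF\big].$$
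For $\deg G\le n+1$, this is at most $C\sqrt{\varepsilon\ell_Nn}\,\|F\|_1\|G\|_1$. ∎

**Theorem A** ([KRYZ], Theorem 1.1 and the Fluctuation–Dissipation Theorem of Section 3). *Let $\lambda>0$, $\varphi\in\mathcal T$ and $\delta>0$. For all large $N$ there is a polynomial $v'$, lying in the chaoses of order at least two, such that*
$$\big\|L(\langle\eta,\varphi\rangle+v')+\nu\langle\eta,A\varphi\rangle\big\|_{-1}\le\delta.$$

The setting of [KRYZ] differs from ours in two harmless ways. First, it keeps the decoupled Ornstein–Uhlenbeck modes above $N$. Conditioning on $\Pi_N\eta$ removes them, since it commutes with the generator and contracts $\|\cdot\|_{-1}$. Second, it has $\varepsilon\ell_N=\lambda^2$ exactly, so its generator is $L'=-S+c_N\mathcal A$ with $c_N\to1$. For polynomials $F$ we have $\|F\|_1\le\|L'F\|_{-1}$, and hence $\|c_N\mathcal AF\|_{-1}\le2\|L'F\|_{-1}$. So replacing $L'$ by $L$ costs $o(1)$.

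### 2.2 Exponential estimates

For a function $Y$ on $H_N$, define the seminorm
$$[Y]=\sup\big\{|E[Y\psi^2]|:\ \psi\in C_c^\infty(H_N),\ \varepsilon\|\psi\|_1^2+E\psi^2\le1\big\}.$$

**Lemma 4.** *Let $Y$ be smooth and $0\le s<t\le T$. If $E[Y\psi^2]\le\|\psi\|_1^2+cE\psi^2$ for all $\psi\in C_c^\infty$, then $\mathbf E\exp\int_s^tY(\eta_r)\,dr\le e^{c(t-s)}$. Consequently, if $[Y]\le\alpha$ and $R>0$, then*
$$\mathbf P\Big(\Big|\int_s^tY(\eta_r)\,dr\Big|>\alpha(T+R)\Big)\le2e^{-R/\varepsilon}.\tag{2.3}$$

*Proof.* Let $\psi_t$ solve $\partial_t\psi=(L+Y)\psi$ in a ball, with Dirichlet boundary condition and $\psi_0=1$. By antisymmetry of $\mathcal A$, we have $\frac12\frac d{dt}E\psi_t^2\le cE\psi_t^2$. Hence $E\psi_t\le e^{ct}$. Apply the Feynman–Kac formula and let the ball grow. For (2.3), apply this to $\pm Y/(\alpha\varepsilon)$ with $c=1/\varepsilon$. ∎

We need three elementary inequalities.

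*Divergences.* Since $E[\psi^2\mathcal D^*G]=2E[\psi\langle G,\mathcal D\psi\rangle]$,
$$[\sqrt\varepsilon\,\mathcal D^*G]\le2\big[|G|^2\big]^{1/2}.\tag{2.4}$$

*A Gaussian Hardy inequality.* For a fixed linear map $\Gamma$, integration by parts gives $E[\psi^2|\Gamma\eta|^2]=|\Gamma|^2E\psi^2+2E[\psi\langle\Gamma\eta,\Gamma D\psi\rangle]$. Therefore
$$E[\psi^2|\Gamma\eta|^2]\le2|\Gamma|^2E\psi^2+4E|\Gamma D\psi|^2,\qquad|\Gamma D\psi|\le\|\Gamma A^{-1/2}\|\,|\mathcal D\psi|.\tag{2.5}$$

*The gap of the high modes.* Given $M\le N$, write
$$\eta=\xi+h,\qquad\xi=\Pi_M\eta,\qquad h=\Pi^h\eta,\qquad\Pi^h=\Pi_N-\Pi_M.$$
Call $j$ *low* if $|k_j|_*\le M$. Let $\psi_0=E[\psi\mid\xi]$. The Poincaré inequality gives $E(\psi-\psi_0)^2\le M^{-2}\|\psi\|_1^2$. For a bounded function $Y$ of $h$, and an event $\mathcal B$ depending only on $h$, it follows that
$$[Y-EY]\le\frac{2\sup|Y|}{M\sqrt\varepsilon},\qquad E[1_{\mathcal B}\psi^2]\le2\mu(\mathcal B)E\psi^2+\frac{2\|\psi\|_1^2}{M^2}.\tag{2.6}$$
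For the first bound, use $E[(Y-EY)\psi_0^2]=0$ and $\psi^2-\psi_0^2=(\psi-\psi_0)(\psi+\psi_0)$.

### 2.3 Intermediate modes

For $\varphi\in H_m$, let $\sigma=\sigma_\varphi$ be the symmetric operator on $H_N$ with $\langle\eta,\sigma\eta\rangle=b(\eta,\varphi,\eta)$. Then $\|\sigma\|\le\|\nabla\varphi\|_\infty$, and the diagonal entries of $\sigma$ vanish by (1.3). Write $b_K(u,\varphi)=b(\Pi_Ku,\varphi,\Pi_Ku)$.

**Lemma 5.** *Let $\varphi\in H_m$, with $m\ge1$ and $2m\le K\le M\le N$. Put $q=b(\eta,\varphi,\eta)-b(h,\varphi,h)$. Then*
$$\|\sqrt\varepsilon\,q\|_{-1}\le C_\varphi\sqrt{\varepsilon\ell_M},\qquad[\varepsilon q-b_K(u,\varphi)]\le C_\varphi\big(\sqrt{\varepsilon\ell_M}+K^{-1}\big).$$

*Proof.* Let $\Theta=\sigma-\Pi^h\sigma\Pi^h-\Pi_K\sigma\Pi_K$ and $\Gamma=A^{-1/2}\Theta$. Since $\operatorname{Tr}\Theta=0$,
$$\varepsilon q-b_K(u,\varphi)=\varepsilon\langle\eta,\Theta\eta\rangle=\varepsilon\,\mathcal D^*(\Gamma\eta).$$
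The range of $\Theta$ involves only modes with $K-m<|k|_*\le M+m$. Thus $|\Gamma|^2\le C_\varphi\ell_M$ and $\|\Gamma\|\le C_\varphi/K$. The second bound follows from (2.4) and (2.5). For the first, omit $\Pi_K\sigma\Pi_K$ from $\Theta$ and use $\|\mathcal D^*(\Gamma\eta)\|_{-1}\le|\Gamma|$. ∎

## 3. A corrector depending only on high modes

In this section $\lambda>0$. Set
$$M_0=e^{\sqrt{\log N}}\quad(d=2),\qquad M_0=N^{9/10}\quad(d=3).$$
Uniformly for $M\in[M_0,M_0^{21/20}]$, and with $\Lambda=M^{1/10}$, we have
$$\varepsilon\ell_M\to0,\qquad\varepsilon M^{d-2}\to0,\qquad\frac{\Lambda^2}{M\sqrt\varepsilon}\to0,\qquad\frac{\Lambda^2\ell_N}{M^2}\to0.\tag{3.1}$$

For $\varphi\in\mathcal T$, define $G_*=(\nu-1)A^{1/2}\varphi+\sqrt\varepsilon A^{-1/2}\Pi^h\sigma h$. Then $E|G_*|^2\le C$, and
$$\mathcal D^*G_*=(\nu-1)\langle\eta,A\varphi\rangle+\sqrt\varepsilon\,b(h,\varphi,h).\tag{3.2}$$

**Proposition 6.** *Let $\varphi\in H_m$ and $\gamma>0$. There are $n$ and $C$ such that the following holds. For all large $N$ there exist $M\in[M_0,M_0^{21/20}]$ and polynomials $g,G_0,\Gamma$ in $h$ alone, of degree at most $n$. They take values in $\mathbb R$, in $H_N$, and in the linear maps $H_M\to H_N$, respectively, and satisfy*
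$$Lg=\mathcal D^*(G-G_*),\qquad G:=G_0+\sqrt\varepsilon\,\Gamma\xi,\tag{3.3}$$
$$\limsup E\big(|G_0|^2+\varepsilon|\Gamma|^2\big)\le\gamma,\qquad\limsup\big|\|g\|_1^2-(\nu-1)\|\varphi\|_V^2\big|\le\gamma,\tag{3.4}$$
$$Eg^2\le CM^{-2},\qquad E|\Gamma A^{-1/2}|^2\le C\ell_NM^{-2}.\tag{3.5}$$

*Proof.* Let $f=\langle\eta,\varphi\rangle$. In Steps 1 and 2, constants do not depend on $n$.

**Step 1: the truncated equation** (following [LY, CGT]). There is a unique $v=v_2+\dots+v_n$, with $v_j$ in the $j$-th chaos, such that $L(f+v)$ has no component in the chaoses $2,\dots,n$. Indeed, this is a finite linear system, and $-E[vLv]=\|v\|_1^2$. Testing with $v$ gives $\|v\|_1\le\|\mathcal Af\|_{-1}\le C$.

Let $s_j=\sum_{i\ge j}\|v_i\|_1^2$. For $3\le j\le n$, test with $\sum_{i\ge j}v_i$ and use Lemma 3:
$$s_{j+1}\le s_j=E[v_j\,\mathcal Av_{j-1}]\le C\sqrt j\,(s_{j-1}-s_{j+1}).$$
Hence $s_{j+1}\le s_{j-1}/(1+c/\sqrt j)$, and so $s_n\le Ce^{-c\sqrt n}$. We can therefore write
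$$L(f+v)=-\langle\eta,\kappa\rangle+r,\qquad\|r\|_{-1}\le\gamma_n:=C\sqrt n\,e^{-c\sqrt n},\tag{3.6}$$
where $r$ is the component of $\mathcal Av_n$ in the chaos $n+1$. The linear map $\varphi\mapsto\kappa$ commutes with translations, so $\kappa\in H_m$. Testing (3.6) with $f+v$ gives $\|f+v\|_1^2=\langle\kappa,\varphi\rangle$.

**Step 2: identification of $\kappa$.** For a basis vector $e\in H_m$, Theorem A gives $F'=\langle\eta,e\rangle+v'$ with $LF'=-\nu\langle\eta,Ae\rangle+r'$ and $\|r'\|_{-1}\le\delta\le1$. In particular $\|F'\|_1\le C$. The identity $E[L(f+v)\,\iota F']=E[(f+v)\,\iota LF']$ reads
$$-\langle\kappa,e\rangle+E[r\,\iota F']=-\nu\langle A\varphi,e\rangle+E[(f+v)\,\iota r'].$$
Since $\delta$ is arbitrary,
$$\limsup|\kappa-\nu A\varphi|\le C\gamma_n,\qquad\limsup\big|\|v\|_1^2-(\nu-1)\|\varphi\|_V^2\big|\le C\gamma_n.\tag{3.7}$$
Fix $n$ so large that the second limit superior is at most $\gamma$, and
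$$\limsup\|L(f+v)+\nu\langle\eta,A\varphi\rangle\|_{-1}^2\le\gamma.\tag{3.8}$$
From now on, constants may depend on $n$.

**Step 3: choice of $M$.** Summing over all powers of two $M$, Lemma 3 gives
$$\sum_MM^{-2}\sum_{|k_j|_*\le M}a_jm_j(v)\le C\sum_jm_j(v)\le C.$$
The number of powers of two in $[M_0,M_0^{21/20}]$ tends to infinity. So we can choose one of them, $M=M(N)$, such that
$$M^{-2}\sum_{j\text{ low}}a_jm_j(v)\to0.\tag{3.9}$$
Set $g=E[v\mid h]$. Conditional expectation preserves each chaos and commutes with $S$ and with derivatives in $h$. Hence $\|g\|_1\le C$, $m_j(g)\le m_j(v)$, and $Eg^2+E|Dg|^2\le CM^{-2}$.

**Step 4: the interaction with low modes.** We have
$$\varepsilon^{-1/2}\mathcal Ag=b(h,Dg,h)+b(\xi,Dg,\eta)+\sum_{j\text{ low}}\eta_j\,b(h,Dg,e_j).$$
For low $j$, define three $H_N$-valued polynomials in $h$ by
$$\langle G_j^1,y\rangle=b(e_j,Dg,A^{-1/2}y),\qquad\langle G_j^2,y\rangle=b(\Pi^hA^{-1/2}y,Dg,e_j),$$
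$$G_j^3=\mathcal DS^{-1}\big(\tau_j(g)-E\tau_j(g)\big).$$
Moving the spatial derivative off $Dg$ gives
$$|G_j^1|\le\|e_j\|_\infty|Dg|\le C|Dg|,\qquad|G_j^2|\le M^{-1}\|\nabla e_j\|_\infty|Dg|\le C|Dg|.$$
Since $S\ge M^2$ on centred functions of $h$, Lemma 3 gives $E|G_j^3|^2\le CM^{-2}a_j\ell_Nm_j(v)$.

The two cancellations used for (2.1) show that
$$\mathcal D^*\Big(\sum_{j\text{ low}}\eta_jG_j^1\Big)=b(\xi,Dg,\eta).$$
Directly from the definitions,
$$\mathcal D^*G_j^2=b(h,Dg,e_j)-\tau_j(g),\qquad\mathcal D^*G_j^3=\tau_j(g)-E\tau_j(g).$$
Both $G_j^2$ and $G_j^3$ take values in the high modes, so a low factor $\eta_j$ can be moved inside $\mathcal D^*$. Define $\Gamma e_j=G_j^1+G_j^2+G_j^3$. Then
$$\mathcal Ag=\sqrt\varepsilon\,b(h,Dg,h)+\sqrt\varepsilon\sum_{j\text{ low}}\eta_j\,E\tau_j(g)+\mathcal D^*(\sqrt\varepsilon\,\Gamma\xi).\tag{3.10}$$
By (3.1) and (3.9),
$$\varepsilon E|\Gamma\xi|^2=\varepsilon E|\Gamma|^2\le C\varepsilon M^{d-2}+C\varepsilon\ell_NM^{-2}\sum_{j\text{ low}}a_jm_j(v)\to0.\tag{3.11}$$
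Also $E|\Gamma A^{-1/2}|^2\le CM^{-2}\big(\ell_M+\ell_N\sum_jm_j(v)\big)$, which completes (3.5).

**Step 5: $g$ is close to $v$.** The difference $\tilde v=v-g$ lies in the chaoses $2,\dots,n$ and is orthogonal to all functions of $h$. Test the equation of Step 1 with $\tilde v$. Using $E[\tilde v\mathcal A\tilde v]=0$ and (3.10), we get
$$\|\tilde v\|_1^2=E[\tilde v(\mathcal Af+\mathcal Ag)]=E\big[\tilde v\big(\sqrt\varepsilon\,q+\mathcal D^*(\sqrt\varepsilon\,\Gamma\xi)\big)\big].$$
Lemma 5 and (3.11) give $\|\tilde v\|_1\to0$. This proves the second part of (3.4). By Lemma 3, we also have $\|L\tilde v\|_{-1}\to0$.

Finally, let
$$\rho=L(f+g)+\nu\langle\eta,A\varphi\rangle-\sqrt\varepsilon\,q-\mathcal D^*(\sqrt\varepsilon\,\Gamma\xi).$$
This function is centred, and $\limsup\|\rho\|_{-1}^2\le\gamma$ by (3.8) and the bounds just proved. By (3.10), $\rho$ is a linear function of $\xi$ plus a polynomial in $h$ of degree at most $n+1$. Therefore $G_0=\mathcal DS^{-1}\rho$ depends only on $h$. It satisfies $\mathcal D^*G_0=\rho$ and $E|G_0|^2=\|\rho\|_{-1}^2$. Together with (3.2) and (3.11), this gives (3.3) and the first part of (3.4). ∎

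## 4. The superexponential fluctuation–dissipation relation

**Proposition 7.** *Assume (1.2). Let $\varphi\in\mathcal T$ and $\delta,R>0$. There are $K_0$ and, for large $N$, smooth functions $F=\langle\eta,\varphi\rangle+\hat g$ with $\sup|\hat g|\to0$, such that the following holds. For each fixed $K\ge K_0$ and $0\le s<t\le T$, both*
$$Y_1=\sqrt\varepsilon\,LF+\nu\langle u,A\varphi\rangle-b_K(u,\varphi)\qquad\text{and}\qquad Y_2=|\mathcal DF|^2-\nu\|\varphi\|_V^2$$
*satisfy*
$$\limsup\varepsilon\log\mathbf P\Big(\Big|\int_s^tY_i(\eta_r)\,dr\Big|>\delta\Big)\le-R.$$

*Proof.* If $\lambda=0$, take $\hat g=0$. Then $Y_2=0$, and Lemma 5 with $M=N$, combined with (2.3), handles $Y_1$.

Now let $\lambda>0$. Apply Proposition 6 with a small $\gamma$, to be fixed at the end.

**Step 1: truncation.** Consider the vector-valued polynomial in $h$
$$Q=\big(Mg,\ \mathcal Dg,\ G_0,\ G_*,\ \sqrt\varepsilon\,\Gamma,\ M\ell_N^{-1/2}\Gamma A^{-1/2}\big),$$
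and put $Z=\sum_{i=0}^n|D^iQ|^2$, with Hilbert–Schmidt norms. Since $E|Q|^2\le C$ and $D^{n+1}Q=0$,
$$EZ\le C,\qquad|DZ|\le2Z,\qquad|D^2Z|\le4Z.$$

Let $\chi=\chi_0(Z/\Lambda^2)$, where $\chi_0:\mathbb R\to[0,1]$ is smooth, equals $1$ on $(-\infty,\frac12]$, and vanishes on $[1,\infty)$. Put
$$\mathcal B=\{Z>\Lambda^2/2\},\qquad\mathcal B'=\mathcal B\cap\{Z\le\Lambda^2\}.$$
Then $|Q|\le\Lambda$ on $\{Z\le\Lambda^2\}$, and $|D\chi|+|D^2\chi|\le C1_{\mathcal B'}$. Since $\deg Z\le2n$, Gaussian hypercontractivity gives
$$EZ^2\le C,\qquad\mu(\mathcal B)\le C\exp(-c\Lambda^{2/n}).\tag{4.1}$$

Set $\hat g=\chi g$, so that $|\hat g|\le\Lambda/M\to0$. From $L(\chi g)=\chi Lg+gL\chi+2\langle\mathcal Dg,\mathcal D\chi\rangle$ and (3.3), we obtain
$$L\hat g=-\mathcal D^*G_*+\mathcal D^*(\chi G)+\mathcal R_1,$$
where
$$\mathcal R_1=\mathcal D^*\big((1-\chi)G_*-g\mathcal D\chi\big)+\langle\mathcal D\chi,\,G-G_*+\mathcal Dg\rangle+g\,\mathcal A\chi.\tag{4.2}$$
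Let $\mathcal R_2=|\mathcal D\hat g|^2-\chi^2|\mathcal Dg|^2$. Both $\mathcal R_1$ and $\mathcal R_2$ vanish outside $\mathcal B$. By (3.2), and because $\mathcal D\hat g\perp A^{1/2}\varphi$,
$$Y_1=\big(\varepsilon q-b_K(u,\varphi)\big)+\sqrt\varepsilon\,\mathcal D^*(\chi G)+\sqrt\varepsilon\,\mathcal R_1,$$
$$Y_2=\chi^2|\mathcal Dg|^2-(\nu-1)\|\varphi\|_V^2+\mathcal R_2.$$

**Step 2: the main terms.** Let $\vartheta$ be a function of $h$ with $0\le\vartheta\le1_{\{Z\le\Lambda^2\}}$. Apply (2.5) in the variable $\xi$, with $h$ fixed. This gives
$$\varepsilon E[\vartheta\psi^2|\Gamma\xi|^2]\le2E[\vartheta\psi^2\varepsilon|\Gamma|^2]+4\Lambda^2\ell_NM^{-2}\,\varepsilon\|\psi\|_1^2.\tag{4.3}$$
The function $Y_0=\chi^2(|G_0|^2+\varepsilon|\Gamma|^2)$ depends only on $h$ and is bounded by $\Lambda^2$. So (4.3), (2.6), (3.1) and (3.4) give
$$[\chi^2|G|^2]\le4[Y_0]+o(1)\le4EY_0+o(1)\le4\gamma+o(1).$$
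In the same way, $\big[\chi^2|\mathcal Dg|^2-E\chi^2|\mathcal Dg|^2\big]\to0$. By (4.1), $E\chi^2|\mathcal Dg|^2-\|g\|_1^2\to0$. Using (2.4) and Lemma 5, we conclude that
$$\limsup\,[Y_1-\sqrt\varepsilon\,\mathcal R_1]\le C_\varphi/K+4\sqrt\gamma,\qquad\limsup\,[Y_2-\mathcal R_2]\le\gamma.\tag{4.4}$$

**Step 3: the remainders for $d=2$.** The dimension of $H_N$ and all its eigenvalues $a_j$ are at most $CN^2$. Hypercontractivity therefore gives the crude bound $E\mathcal R_i^2\le N^C$. Hence $E|\mathcal R_i|\le N^C\mu(\mathcal B)^{1/2}$. Moreover,
$$\Lambda^{2/n}\ge e^{\sqrt{\log N}/(5n)}\gg\log N\asymp1/\varepsilon.$$
Thus $\varepsilon\log E|\mathcal R_i|\to-\infty$ by (4.1). Stationarity and Markov's inequality give
$$\varepsilon\log\mathbf P\Big(\int_0^T|\mathcal R_i(\eta_r)|\,dr>\delta/2\Big)\to-\infty.$$

**Step 4: the remainders for $d=3$.** Here $\varepsilon\asymp1/N$. We claim that
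$$[\sqrt\varepsilon\,\mathcal R_1]+[\mathcal R_2]\le C\omega,\qquad\omega:=\Lambda N^{3/2}M^{-2}\le N^{-1/5}.\tag{4.5}$$
Take $\psi$ with $\varepsilon\|\psi\|_1^2+E\psi^2\le1$. Then $\|\psi\|_1^2\le CN$. By (2.6) and (4.1),
$$p:=E[1_{\mathcal B}\psi^2]\le CN/M^2\le C\omega^2.$$
Note also that $|\mathcal D\chi|\le CN1_{\mathcal B'}$.

*(a)* Both $|g\mathcal D\chi|^2$ and $|\mathcal R_2|$ are at most $C\Lambda^2N^2M^{-2}1_{\mathcal B}$. Their seminorms are therefore at most $C\omega^2$.

*(b)* The map $\Gamma_*=A^{-1/2}\Pi^h\sigma\Pi^h$ satisfies $|\Gamma_*|^2\le CN$ and $\|\Gamma_*\|\le C/M$. Applying (2.5) to $\psi(1-\chi)$ gives
$$E[\psi^2(1-\chi)^2|G_*|^2]\le Cp+C\varepsilon M^{-2}(\|\psi\|_1^2+1)\le C\omega^2.$$
By (a), (b) and (2.4), the first term of (4.2) contributes at most $C\omega$.

*(c)* By (4.3) with $\vartheta=1_{\mathcal B'}$,
$$E[1_{\mathcal B'}\psi^2|G-G_*+\mathcal Dg|^2]\le C\Lambda^2p+C\Lambda^2N/M^2\le C\Lambda^2N/M^2.$$
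By Cauchy–Schwarz, the second term of (4.2) contributes at most
$$C\sqrt\varepsilon\,Np^{1/2}\cdot\Lambda N^{1/2}/M\le C\omega.$$

*(d)* For the last term, (2.1) and Cauchy–Schwarz give
$$\sqrt\varepsilon\,|E[\psi^2g\,\mathcal A\chi]|=\varepsilon\,|E\,b(\eta,D(\psi^2g),D\chi)|\le\varepsilon\,X_1^{1/2}X_2^{1/2},$$
where
$$X_1=E\big[\psi^2\|\eta\otimes D\chi\|_{L^2}^2\big],\qquad X_2=E\big[1_{\mathcal B'}|2g\mathcal D\psi+\psi\mathcal Dg|^2\big]\le C\Lambda^2N/M^2.$$
To bound $X_1$, fix $x\in\mathbb T^3$ and components $\alpha,\beta$. For $y\in H_N$,
$$|y^\alpha(x)|^2\le CN^3|y|^2,\qquad|y^\alpha(x)|^2\le CN|A^{1/2}y|^2.$$
Apply (2.5) to the map $y\mapsto y^\alpha(x)$ and the function $\psi\,(D\chi)^\beta(x)$. Sum over $\alpha,\beta$ and integrate over $x$. This yields
$$X_1\le CN^3E\big[\psi^2(|D\chi|^2+|D^2\chi|^2)\big]+CN\,E\big[|D\chi|^2|\mathcal D\psi|^2\big]\le CN^3p+CN^2\le CN^4/M^2.$$
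Hence $\varepsilon X_1^{1/2}X_2^{1/2}\le C\omega$, which proves (4.5).

**Conclusion.** Choose $\gamma$ and $K_0$ so that the right-hand sides in (4.4) are less than $\delta/(2(T+R))$. Then apply (2.3), together with Step 3 or Step 4. ∎

## 5. Proof of the main results

We first treat $\bar u=0$, and write $I=I_0$.

### 5.1 Exponential tightness

Let $0\le s<t\le T$, $\tau=t-s$ and $p=1/\varepsilon$. Write $\|\cdot\|_p$ for the norm of $L^p(\mathbf P)$.

For $e_j\in H_N$, (1.3) gives $b(u,e_j,u)=\mathcal D^*G$, where $G=\varepsilon\Gamma\eta$ and $\Gamma=A^{-1/2}\sigma_{e_j}$. Here $\|\Gamma\|^2\le Ca_j$ and $|\Gamma|^2\le Ca_j\ell_N$. For every real $\rho$, the function $\rho\mathcal D^*G-\rho^2|G|^2$ satisfies the hypothesis of Lemma 4 with $c=0$.

Let $X=\int_s^tb(u,e_j,u)\,dr$. Cauchy–Schwarz, Jensen's inequality and stationarity give
$$\mathbf Ee^{\rho X}\le\Big(\mathbf E\,e^{4\rho^2\int_s^t|G|^2dr}\Big)^{1/2}\le\Big(E\,e^{4\rho^2\tau\varepsilon^2|\Gamma\eta|^2}\Big)^{1/2}.$$
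Take $\rho=\pm c/(\varepsilon\sqrt{a_j\tau})$ with $c$ small. The Gaussian integral is then at most $e^{C\ell_N}\le e^{Cp}$. Since $x^p\le p^pe^x$ for $x\ge0$, we obtain $\|X\|_p\le C\sqrt{a_j\tau}$.

We also have $\|\langle u_t,e_j\rangle\|_p\le C$. The linear drift and the noise in (1.1) thus contribute at most $Ca_j\tau$ and $C\sqrt{a_j\tau}$ to an increment. Hence, for $0<\beta\le\frac12$,
$$\|\langle u_t-u_s,e_j\rangle\|_p\le C\min\big(1,\sqrt{a_j\tau}\big)\le C(a_j\tau)^\beta.$$

Choose $\beta$ and $\theta'$ with $d/2+2\beta<\theta'<\theta$. By Minkowski's inequality, $\|u_t-u_s\|_{H^{-\theta'}}$ has $L^p$ norm at most $C\tau^\beta$. Dyadic chaining then bounds the $L^p$ norm of $\|u\|_{C^{\beta/2}([0,T];H^{-\theta'})}$, uniformly for $p\ge4/\beta$. So this Hölder norm exceeds $R$ with probability at most $(C/R)^{1/\varepsilon}$. Its balls are relatively compact in $\mathbb X$, which proves exponential tightness.

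### 5.2 Exponential martingales

A *test triple* $z=(t,\zeta,\varphi)$ consists of a time $t\in[0,T]$, a field $\zeta\in\mathcal T$, and a step function $\varphi=\sum_i\varphi_i1_{[t_i,t_{i+1})}$ with values in $\mathcal T$. We require $t$ to be a partition point. For $w\in\mathbb X$, set
$$\begin{aligned}\Phi_{z,K}(w)={}&\langle w_t,\zeta\rangle-\tfrac12|\zeta|^2+\sum_i\langle w_{t_{i+1}}-w_{t_i},\varphi_i\rangle\\&+\int_0^T\Big(\nu\operatorname{sgn}(r-t)\langle w_r,A\varphi_r\rangle-b_K(w_r,\varphi_r)-\nu\|\varphi_r\|_V^2\Big)dr.\end{aligned}$$
This functional is continuous on $\mathbb X$. If $\sup_r|w_r|<\infty$, it converges as $K\to\infty$ to a limit $\Phi_z(w)$, in which $b(w,\varphi,w)$ replaces $b_K(w,\varphi)$.

**Lemma 8.** *For each $z$ there is a constant $C_z$ with the following property. For all $\delta\in(0,1)$ and $R>0$, there are random variables $\mathcal E>0$, defined for large $N$, with $\mathbf E\mathcal E=1$ and $\mathbf E\mathcal E^2\le e^{C_z/\varepsilon}$, such that for every sufficiently large fixed $K$,*
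$$\limsup\varepsilon\log\mathbf P\big(|\varepsilon\log\mathcal E-\Phi_{z,K}(u)|>\delta\big)\le-R.$$

*Proof.* Let $J$ be the number of intervals in the partition. Take $F_i$ from Proposition 7, for $\varphi_i$ and accuracy $\delta/(4J)$.

On $[t,T]$, concatenate the Dynkin martingales of the functions $\varepsilon^{-1/2}F_i$, using $F_i$ on $[t_i,t_{i+1}]$. Call the result $\mathcal M^+$. The $i$-th interval contributes
$$\sqrt\varepsilon\,\big(F_i(\eta_{t_{i+1}})-F_i(\eta_{t_i})\big)-\int_{t_i}^{t_{i+1}}\big(\sqrt\varepsilon\,LF_i+|\mathcal DF_i|^2\big)\,dr$$
to $\varepsilon(\mathcal M^+-\frac12\langle\mathcal M^+\rangle)$. Outside the exceptional events of Proposition 7, this is within $\delta/J$ of the corresponding part of $\Phi_{z,K}(u)$.

Construct $\mathcal M^-$ in the same way from the reversed process in (2.2), using $F_i$ on the reversed interval. The reversal preserves the increment and the quadratic term, and changes the sign of $\nu\langle u,A\varphi_i\rangle$. This matches the factor $\operatorname{sgn}(r-t)$.

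Let $c=1+\nu\int_0^T\|\varphi\|_V^2$. Stop each martingale when its quadratic variation reaches $2c/\varepsilon$. Outside the exceptional events, no stopping occurs. Let $\mathcal E^\pm$ be the terminal values of the stopped stochastic exponentials. Given $\eta_t$, they are independent, have mean $1$, and have second moments at most $e^{2c/\varepsilon}$. Take
$$\mathcal E=e^{(\langle u_t,\zeta\rangle-|\zeta|^2/2)/\varepsilon}\,\mathcal E^+\mathcal E^-,\qquad C_z=|\zeta|^2+4c.\qquad∎$$

**Lemma 9.** *If $w\in\mathbb X$ and $\sup_r|w_r|<\infty$, then $I(w)=\sup_z\Phi_z(w)$. The level sets of $I$ are compact, and $\Phi_{z,K}\to\Phi_z$ uniformly on each of them.*

*Proof.* Suppose the supremum is finite. Step functions with values in $\mathcal T$ are dense in $L^2(0,T;V)$. Taking $t=0$ and $t=T$, the Riesz theorem shows that both $\partial_tw+B(w)\pm\nu Aw$ belong to $L^2(0,T;V')$. Hence $w\in L^2(0,T;V)$ and $\mathfrak f=\mathfrak f(w)\in L^2(0,T;V')$.

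For any $w$ with these two properties, the supremum over $\zeta$ and $\varphi$ at fixed $t$ equals
$$\tfrac12|w_t|^2+\frac1{4\nu}\int_0^t\|\mathfrak f-2\nu Aw\|_{V'}^2+\frac1{4\nu}\int_t^T\|\mathfrak f\|_{V'}^2.$$
Expanding the square and taking the supremum over $t$ gives $I(w)$.

This formula shows that $\{I\le c\}$ is contained in the closed set
$$\Big\{\sup_r|w_r|^2\le2c,\quad\nu\int_0^T\|w\|_V^2\le4c\Big\}.$$
On this set $|\Phi_{z,K}-\Phi_z|\le C/K$, so each $\Phi_z$ is continuous there. Hence $\{I\le c\}$ is closed. On $\{I\le c\}$, the paths are bounded in $H$, and the equation makes each coordinate $\langle w,e_j\rangle$ equicontinuous. Compactness follows from the Arzelà–Ascoli theorem. ∎

### 5.3 The upper bound

For $w\in\mathbb X$, let
$$\underline I(w)=-\lim_{\rho\downarrow0}\limsup\varepsilon\log\mathbf P(\|u-w\|_{\mathbb X}<\rho).$$
Lemma 8, Markov's inequality and the continuity of $\Phi_{z,K}$ give
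$$\underline I(w)\ge\min\{R,\ \Phi_{z,K}(w)-\delta\}$$
for all large $K$. Triples with $\varphi=0$ show that $\underline I(w)=\infty$ unless $\sup_r|w_r|<\infty$. In the latter case, let $K\to\infty$, and then $\delta\to0$ and $R\to\infty$. Lemma 9 gives $\underline I\ge I$. A covering argument yields the upper bound for compact sets, and exponential tightness extends it to closed sets.

### 5.4 The lower bound

Let $O$ be open, and let $U\in O\cap L^4$ have finite rate. We show that
$$\liminf\varepsilon\log\mathbf P(O)\ge-\tfrac12|U_0|^2-\frac1{4\nu}\int_0^T\|\mathfrak f(U)\|_{V'}^2.\tag{5.1}$$

**Reduction to finitely many modes.** The spatial Fejér means $U^m$ converge to $U$ in $\mathbb X$, in $L^4$ and in $L^2(0,T;V)$. Also $U_0^m\to U_0$ in $H$. The $L^4$ convergence gives $B(U^m)\to B(U)$ in $L^2(0,T;V')$, and so $\mathfrak f(U^m)\to\mathfrak f(U)$ in that space. We may therefore assume that $U\in H^1(0,T;H_m)$ for some $m$.

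**Choice of the tilt.** Choose a step function $\varphi$ with $\|2\nu A\varphi-\mathfrak f(U)\|_{L^2(0,T;V')}\le\gamma$. Let
$$z=(0,U_0,\varphi),\qquad c_*=\tfrac12|U_0|^2+\nu\int_0^T\|\varphi\|_V^2.$$
For $w$ of finite rate,
$$I(w)-\Phi_z(w)=\tfrac12|w_0-U_0|^2+\frac1{4\nu}\int_0^T\|\mathfrak f(w)-2\nu A\varphi\|_{V'}^2+\operatorname{Def}(w).\tag{5.2}$$

Suppose (5.2) vanishes. Then $\Phi_z(w)=c_*$, and $w$ is a weak solution with datum $U_0$ and force $2\nu A\varphi$ that satisfies the energy inequality. Test the equation for $w$ with $U$, and the equation for $U$ with $w$ and with $U$. For $y=w-U$, this gives the usual relative energy inequality
$$\tfrac12|y_t|^2+\nu\int_0^t\|y\|_V^2\le\int_0^t\big(-b(y,U,y)+\langle2\nu A\varphi-\mathfrak f(U),y\rangle\big).$$
By Gronwall's lemma, $\sup_t|y_t|\le C_U\gamma$. So, for small $\gamma$, every zero of (5.2) lies in $O$.

**Concentration under the tilt.** Fix $\beta>0$ and put $c_1=C_z+1$. The set
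$$\mathcal C=\{I\le c_1+1\}\cap\big(O^c\cup\{\Phi_z\ge c_*+\beta\}\big)$$
is compact and contains no zero of (5.2). By lower semicontinuity, $I-\Phi_z\ge3\delta$ on $\mathcal C$ for some $0<\delta<\min(\beta,\frac12)$.

Take $\mathcal E$ from Lemma 8, with this $\delta$ and with $R=c_1$. Take $K$ large enough for that lemma, and such that $|\Phi_{z,K}-\Phi_z|\le\delta$ on $\{I\le c_1+1\}$. Define
$$\Psi=\min(\Phi_{z,K},c_1),\qquad\mathcal C'=O^c\cup\{\Phi_{z,K}\ge c_*+2\beta\}.$$
A point of the closed set $\mathcal C'$ either belongs to $\mathcal C$ or has $I>c_1+1$. In both cases $\Psi-I\le-2\delta$. The function $\Psi$ is continuous and bounded above. So Section 5.3 and the upper half of Varadhan's lemma [DZ, §4.3] give
$$\limsup\varepsilon\log\mathbf E\big[e^{\Psi(u)/\varepsilon};\,u\in\mathcal C'\big]\le-2\delta.$$

Let $\mathcal G$ be the event on which $|\varepsilon\log\mathcal E-\Phi_{z,K}(u)|\le\delta$ and $\varepsilon\log\mathcal E\le c_1$. Lemma 8 and the second moment bound give $\mathbf E[\mathcal E;\mathcal G^c]\to0$. On $\mathcal G$ we have $\mathcal E\le e^{(\Psi(u)+\delta)/\varepsilon}$, so $\mathbf E[\mathcal E;\mathcal G,\,u\in\mathcal C']\to0$ as well. Since $\mathbf E\mathcal E=1$, for large $N$ we get
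$$\tfrac12\le\mathbf E[\mathcal E;\mathcal G,\,u\notin\mathcal C']\le e^{(c_*+3\beta)/\varepsilon}\,\mathbf P(O).$$
Letting $\beta\to0$ and then $\gamma\to0$ proves (5.1).

### 5.5 General initial profiles

The density of $\mathbf P^{\bar u}$ with respect to $\mathbf P$ is
$$\exp\Big(\varepsilon^{-1}\big(\langle u_0,\bar u\rangle-\tfrac12|\Pi_N\bar u|^2\big)\Big).$$
Its second moment is at most $e^{|\bar u|^2/\varepsilon}$. By Cauchy–Schwarz, exponential tightness transfers to $\mathbf P^{\bar u}$. So does the local upper bound at every point where $I=\infty$.

Under both laws, $\langle u_0,\bar u-\Pi_K\bar u\rangle$ is Gaussian. Its mean is at most $|\bar u-\Pi_K\bar u|^2$ in absolute value, and its variance is at most $\varepsilon|\bar u-\Pi_K\bar u|^2$. Given $\delta$ and $R$, and for $K$ large, it therefore exceeds $\delta$ in absolute value with probability at most $2e^{-R/\varepsilon}$.

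The functional $w\mapsto\langle w_0,\Pi_K\bar u\rangle$ is continuous on $\mathbb X$. Hence, at points of finite rate, the local upper and lower bounds transfer to $\mathbf P^{\bar u}$, with rate
$$I(w)-\langle w_0,\bar u\rangle+\tfrac12|\bar u|^2=I_{\bar u}(w).$$
Each level set of $I_{\bar u}$ lies in a level set of $I$, on which $\langle w_0,\bar u\rangle$ is continuous. It is therefore compact. This proves Theorem 1. ∎

**Proof of Corollary 2.** The upper bound applied to $\mathbb X$ shows that $\mathcal L$ is nonempty. Let $C=\{w:\operatorname{dist}_{\mathbb X}(w,\mathcal L)\ge\delta\}$. By Theorem 1, $\mathbf P^{\bar u}(C)\le e^{-c/\varepsilon}$ for some $c>0$ and all large $N$.

Let $\mathbf Q$ be the path law in the corollary. Its entropy relative to $\mathbf P^{\bar u}$ equals the relative entropy of the initial laws. The entropy inequality gives
$$\mathbf Q(C)\le\frac{\log2+o(1/\varepsilon)}{c/\varepsilon}\to0.$$
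For $d=2$, Leray solutions are unique. ∎
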